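\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{On products of primes represented by $aX^2+bY^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For coprime $a,b>0$ and any $k\ge2$, we prove unconditionally that $ax^2+by^3$ is a product of exactly $k$ primes for $\gg X^{5/6}(\log X)^{-106}$ pairs $x\le X^{1/2}$, $y\le X^{1/3}$. The optimal exponent $5/6$ was previously obtained by Merikoski under a conjecture on Hecke eigenvalues. We also show that the pointwise form of that conjecture is false in the range in which he uses it to count primes. The case $k=1$ remains open. Our main tool is a Type II estimate that comes from a nilpotent group of symmetries of a quadric in seven variables.
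\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Friedlander and Iwaniec \cite{FI} and Heath-Brown \cite{HB} broke the parity barrier for the thin polynomials $X^2+Y^4$ and $X^3+2Y^3$ by factoring them over a number field. The polynomial $aX^2+bY^3$ is absolutely irreducible, and much less is known about it. It becomes a norm if $y$ is restricted to squares, but this keeps only $X^{2/3}$ of the $X^{5/6}$ pairs $x\le X^{1/2}$, $y\le X^{1/3}$.

Merikoski \cite{M} treated the full polynomial under a hypothesis. Let $d>0$ be a fundamental discriminant. Let $\lambda_{\chi\xi^\ell}(n)$ be the sum of the Hecke character $\chi\xi^\ell$ over the ideals of norm $n$ in $\Q(\sqrt d)$, where $\chi$ is a class group character and $\ell\in\Z$ is the archimedean frequency. The main assertion of his Conjecture $\mathrm C_a(\eps)$ is that, for $\chi\xi^\ell\ne1$, integers $c_1,c_2>0$, and $B_1,B_2>1$,
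\begin{equation}\label{eq:conj}
\sum_{\substack{y_1\le B_1,\ y_2\le B_2\\ a\mid c_1y_1^3-c_2y_2^3}}
\lambda_{\chi\xi^\ell}\Bigl(\frac{|c_1y_1^3-c_2y_2^3|}{a}\Bigr)
\ll \max\{B_1^2,B_2^2,c_1^2,c_2^2,d,\ell^2\}^{\eps}(B_1+B_2).
\end{equation}
From the conjecture for all $\eps>0$ he deduces an asymptotic formula for primes $ax^2+by^3$ \cite[Theorem 1.1]{M}. He also deduces lower bounds of the right order for primes when $\eps=1/17$, and for products of $k\ge2$ primes when $\eps<1/4$ \cite[Theorem 1.2]{M}.

Unconditionally, the sequence has level of distribution $5/9$ \cite[Proposition 4.2]{M}, and Ter\"av\"ainen \cite[Theorem 2.12]{Ter} showed that the Liouville function changes sign on it infinitely often. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} recently found products of exactly $k\geq 2$ primes among the values $x^2+h\le X$ for almost all $h\le H$, provided that $H\ge X^{1/3+\eps}$. Their exceptional set may contain all the cubes.

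Our main result needs no hypothesis.

\begin{theorem}\label{thm:main}
Let $a,b>0$ be coprime and let $k\ge2$. For large $X$, the number of pairs of positive integers $x\le X^{1/2}$, $y\le X^{1/3}$ such that $ax^2+by^3$ is a product of exactly $k$ distinct primes is
\[
\gg_{a,b,k}\frac{X^{5/6}}{(\log X)^{106}}.
\]
\end{theorem}

This is best possible apart from the power of the logarithm, which we have not optimized. In particular, $\mu(ax^2+by^3)$ takes each of the values $\pm1$ for that many pairs. We derive the theorem from an unconditional asymptotic formula for a weighted count, Theorem \ref{thm:asymp}.

We stress what is not proved. Theorem \ref{thm:main} removes the hypothesis from the second half of \cite[Theorem 1.2]{M} at the cost of a power of $\log X$. It does not cover $k=1$, so it falls short of an unconditional version of \cite[Theorem 1.1]{M}. Our second result shows that one cannot get such a version by proving the conjecture as it stands.

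\begin{theorem}\label{thm:false}
Conjecture $\mathrm C_a(\eps)$ is false for every $a\ge1$ and every $\eps<1/16$.
\end{theorem}

Thus the stated hypotheses of \cite[Theorems 1.1 and 1.3]{M}, and of the first half of \cite[Theorem 1.2]{M}, never hold. The counterexample uses genus characters. It says nothing against \eqref{eq:conj} for cusp forms. Nor does it contradict the averaged Conjecture $\mathrm L_{a,b}(\eps)$, which Merikoski points out is enough for his arguments \cite[Remark 7.1]{M}.

\subsection{Applications to elliptic curves}
The number of elliptic curves over $\Q$ of conductor at most $X$ is expected to be of order $X^{5/6}$. Howe and Joshi \cite{HJ} showed that infinitely many conductors have at most two prime factors. We obtain the following.

\begin{corollary}
For large $X$ there are $\gg X^{5/6}(\log X)^{-106}$ non-isomorphic elliptic curves over $\Q$ whose conductor is at most $X$ and is a product of exactly two distinct primes.
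\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $(a,b,k)=(27,64,2)$ and with $X/91$ in place of $X$. If $27x^2+64y^3$ is square-free, then $\pm x=4u+1$ for an integer $u$. The curve $\eta^2+\eta=\xi^3+y\xi+u$ has discriminant $-27x^2-64y^3$. Hence this model is minimal and the conductor is $27x^2+64y^3$. The invariants $c_4=-48y$ and $c_6=\mp216x$ determine $(x,y)$.
\end{proof}

\subsection{Overview}
This sketch takes $a=b=1$ and is not part of the proof.

\subsubsection{Factorizations}
If $Q$ is a symmetric bilinear form on $\Z^2$, then
\begin{equation}\label{eq:gram}
Q(z,z)Q(w,w)=Q(z,w)^2+\det Q\cdot\det(z,w)^2.
\end{equation}
So every integer point on the quadric $\det Q=\det(z,w)$ gives a factorization $mn=x^2+y^3$. There are about $X^{5/6}$ points of height $X^{1/6}$, and they give $m,n\approx X^{1/2}$. For a fixed $y$, this is the description of forms of determinant $y^3$ by Hecke orbits used by Grimmelt and Merikoski \cite[Section 3.3]{GM}. The new ingredient is to use symmetries of the quadric that change $y$.

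\subsubsection{Type I sums}
Congruence conditions on $m$ and $n$ are handled by the circle method on the quadric. A level of $X^{o(1)}$ is enough.

\subsubsection{Type II sums}
The quadric has a one-parameter group of automorphisms that fixes $n$, and another that fixes $m$. Together they generate a three-step nilpotent group, whose centre contains maps sending $n$ to $n+hw_2^3$. Three applications of Cauchy--Schwarz therefore bound $\sum\alpha_m\beta_n$ by an average of $\beta_n\beta_{n+hw_2^3}$. This is small whenever $\beta$ has small Fourier coefficients.

The region of summation must be almost invariant under many steps of both groups. We achieve this by skewing it by a factor $T$, after which it sees a proportion $T^{-2}$ of the factorizations. When $m\asymp n$, a power of $\log X$ suffices for $T$. For $n\approx X^{1/2-\theta}$ we would need $T^2\ge X^{\theta}$, and this is why the method does not detect primes.

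The use of Cauchy--Schwarz is modelled on Bergelson's PET induction \cite{Ber}, which Tao and Ziegler \cite{TZ} applied to the primes with polylogarithmic shifts. It also resembles the bounds of Ershov and Jaikin-Zapirain \cite{EJ} for angles between fixed subspaces in representations of nilpotent groups. Green and Sawhney \cite{GS} earlier controlled Type II sums by uniformity norms, for the forms $p^2+nq^2$.

\section{A quadric in seven variables}

\subsection{The parametrization}
Put $\kappa=ab$. We write a vector in $\R^7$ as
\[
\vv=(A,B,C,z_1,z_2,w_1,w_2)=(Q,z,w),
\]
where $Q$ is the bilinear form with matrix $\left(\begin{smallmatrix}A&B\\B&C\end{smallmatrix}\right)$. Define
\[
y(\vv)=z_1w_2-z_2w_1,\qquad F(\vv)=AC-B^2-\kappa y(\vv).
\]
By \eqref{eq:gram}, on the quadric $F=0$ we have
\begin{equation}\label{eq:factor}
Q(z,z)Q(w,w)=Q(z,w)^2+\kappa y^3.
\end{equation}
The group $\SL_2(\Z)$ acts by $\gamma(Q,z,w)=(Q\circ\gamma^{-1},\gamma z,\gamma w)$. This preserves $F$ and each quantity in \eqref{eq:factor}.

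\begin{lemma}\label{le:orbit}
Let $n$ be a prime, let $0<y<n$, and let $\xi\in\Z$. The integer zeros of $F$ with $Q(w,w)=n$, $Q(z,w)=\xi$ and $y(\vv)=y$ form at most one $\SL_2(\Z)$-orbit.
\end{lemma}

\begin{proof}
The vector $w$ is primitive because $n$ is prime, so we may move it to $(1,0)$. Then $A=n$ and $z_2=-y$. Using the stabilizer of $w$ we arrange that $0\le B<n$. The equation $\xi=nz_1-By$ now determines $B$ and $z_1$, and $F=0$ determines $C$.
\end{proof}

\subsection{Unipotent symmetries}
Define linear maps of $\R^7$ by
\begin{align*}
U_s\vv&=(A,\ B+\kappa sw_2,\ C-2\kappa sw_1,\ z_1-2sB-\kappa s^2w_2,\ z_2+2sA,\ w_1,\ w_2),\\
V_t\vv&=(A,\ B+\kappa tz_2,\ C-2\kappa tz_1,\ z_1,\ z_2,\ w_1+2tB+\kappa t^2z_2,\ w_2-2tA),\\
Z_h\vv&=(A,\ B,\ C+\kappa hw_2,\ z_1+hA,\ z_2,\ w_1,\ w_2),
\end{align*}
and put $U_{s,t}=V_t^{-1}U_sV_t$. We give the seven coordinates, in order, the weights $0,4$ for $A,C$, the weight $2$ for $B$, and the weights $3,1,3,1$ for $z_1,z_2,w_1,w_2$.

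\begin{lemma}\label{le:group}
The maps $U_s$, $V_t$, $Z_h$ form one-parameter groups that preserve $F$. The map $U_s$ fixes $Q(w,w)$, the map $V_t$ fixes $Q(z,z)$, and $Z_h$ adds $\kappa hw_2^3$ to $Q(w,w)$. Moreover,
\begin{equation}\label{eq:comm}
U_{s,t}^{-1}\,U_r\,U_{s,t}=U_r\,Z_{12\kappa rst}.
\end{equation}
\end{lemma}

\begin{proof}
The invariance statements follow by substitution. We have $U_s=\exp(s\mathsf u)$, $V_t=\exp(t\mathsf v)$ and $Z_h=\exp(h\mathsf z)$, where
\begin{align*}
\mathsf u(\vv)&=(0,\kappa w_2,-2\kappa w_1,-2B,2A,0,0),\\
\mathsf v(\vv)&=(0,\kappa z_2,-2\kappa z_1,0,0,2B,-2A),\\
\mathsf z(\vv)&=(0,0,\kappa w_2,A,0,0,0).
\end{align*}
One computes
\[
[\mathsf u,\mathsf v](\vv)=-2\kappa(0,2A,4B,z_2,0,w_2,0),\qquad [\mathsf u,[\mathsf u,\mathsf v]]=12\kappa\mathsf z.
\]
Both $\mathsf u$ and $\mathsf v$ raise the weight by one. A commutator of length four therefore has the shape $\vv\mapsto(0,0,cA,0,0,0,0)$. It lies in the orthogonal Lie algebra of $F$, which forces $c=0$. Hence commutators of length three are central.

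It follows that the generator $\mathsf u_t=V_t^{-1}\mathsf uV_t$ of $U_{s,t}$ is $\mathsf u+t[\mathsf u,\mathsf v]$ plus a central element. So $[\mathsf u,\mathsf u_t]=12\kappa t\mathsf z$ and $U_{s,t}^{-1}\mathsf uU_{s,t}=\mathsf u+12\kappa st\mathsf z$. Exponentiating gives \eqref{eq:comm}.
\end{proof}

\section{Lemmas}
From now on $\ell$ denotes a prime, $\tau$ is the divisor function, and $e(\theta)=e^{2\pi i\theta}$. Put
\[
\LL=\log X,\qquad W=\exp(\LL^{1/10}),\qquad P(W)=\prod_{\ell<W}\ell.
\]
We use the fundamental lemma of the sieve in the following form \cite[Lemma 6.3]{IK}.

\begin{lemma}\label{le:fl}
There are weights $|\lambda_r^\pm|\le1$, supported on $r\mid P(W)$ with $r\le\exp(\LL^{1/2})$, such that
\[
\sum_{r\mid n}\lambda^-_r\le\mathbf 1_{\gcd(n,P(W))=1}\le\sum_{r\mid n}\lambda_r^+
\]
and the following holds. If $\varrho$ is multiplicative, $0\le\varrho(\ell)\le2/\ell+O(\ell^{-2})$, and $\varrho(\ell)$ is bounded away from $1$, then
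\[
\sum_r\lambda_r^\pm\varrho(r)=\bigl(1+O(\exp(-\LL^{2/5}))\bigr)\prod_{\ell<W}(1-\varrho(\ell)).
\]
\end{lemma}

Let $\Lambda'(n)=\log n$ if $n\ge W$ is prime, and let $\Lambda'(n)=0$ otherwise. We compare it with the Cram\'er model
\[
\Lambda^\sharp(n)=\frac{P(W)}{\varphi(P(W))}\mathbf 1_{\gcd(n,P(W))=1}.
\]
The next estimate is standard; compare \cite{TT}.

\begin{lemma}\label{le:vino}
For $N\asymp X^{1/2}$ and any $K>0$, uniformly in $\theta\in\R$,
\[
\sum_{n\le N}(\Lambda'(n)-\Lambda^\sharp(n))e(\theta n)\ll_K N\LL^{-K}.
\]
\end{lemma}

\begin{proof}
Take $K'$ large in terms of $K$. Choose a reduced fraction $u/s$ with $s\le N\LL^{-K'}$ and $|s\theta-u|\le\LL^{K'}/N$.

Suppose that $s\le\LL^{K'}$. By the Siegel--Walfisz theorem and Lemma \ref{le:fl}, each of $\Lambda'$ and $\Lambda^\sharp$ has sum $\mathbf 1_{\gcd(v,s)=1}N'/\varphi(s)+O(N\LL^{-3K'})$ over $n\le N'$, $n\equiv v\pmod s$, for all $N'\le N$. Partial summation gives the claim.

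Suppose that $s>\LL^{K'}$. Vinogradov's bound \cite[Theorem 3.1]{V} handles $\Lambda'$. By Lemma \ref{le:fl} we may replace the indicator in $\Lambda^\sharp$ by $\sum_{r\mid n}\lambda_r^+$. The resulting sum is
\[
\ll\LL\sum_{r\le\exp(\LL^{1/2})}\min\{N/r,\|r\theta\|^{-1}\}\ll N\LL^{2-K'}
\]
by \cite[Lemma 2.2]{V}.
\end{proof}

\begin{lemma}\label{le:cubes}
Let $|\beta_n|\le1$ be supported on $[1,N]$, and suppose that $\widehat\beta(\theta)=\sum_n\beta_ne(\theta n)$ satisfies $|\widehat\beta|\le\eta N$ everywhere. Then for integers $h\ne0$ and $H,R\ge1$,
\[
\frac1{NR}\sum_{n\in\Z}\sum_{0<|u|\le R}\Bigl|\frac1H\sum_{1\le j\le H}\beta_{n+jhu^3}\Bigr|^2\ll\frac1H+\eta^{1/5}\Bigl(\frac N{R^3}\Bigr)^{1/10}.
\]
\end{lemma}

\begin{proof}
Expand the square. The diagonal contributes $O(1/H)$. Let $G(\theta)=\sum_{0<|u|\le R}e(\theta u^3)$. The circle method for ten cubes gives $\int_0^1|G|^{10}\ll R^7$ (see \cite[Chapter 2]{V}). For an integer $h'\neq0$, H\"older's inequality and Parseval's identity now give
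\[
\Bigl|\sum_{n,u}\beta_n\overline{\beta_{n+h'u^3}}\Bigr|
\le\int_0^1|\widehat\beta(\theta)|^2|G(h'\theta)|\,\mathrm d\theta
\ll\bigl((\eta N)^{2/9}N\bigr)^{9/10}R^{7/10}.
\]
This bounds the off-diagonal terms.
\end{proof}

\section{Set-up and arithmetic information}
Implied constants may depend on $a,b,k$ and on the fixed choices below.

Let $d_0$ be a product of $k-2$ distinct primes not dividing $6ab$, and put $q=6a^2bd_0^2$. Define
\[
m(\vv)=\frac{Q(z,z)}{ad_0},\qquad n(\vv)=Q(w,w),\qquad x(\vv)=\frac{Q(z,w)}a.
\]
We often omit the argument $\vv$. By \eqref{eq:factor},
\begin{equation}\label{eq:main}
ax^2+by^3=d_0mn\qquad\text{whenever }F(\vv)=0.
\end{equation}
For any $x_0,y_0$, the vector
\begin{equation}\label{eq:point}
(1,\ 0,\ \kappa y_0,\ ax_0,\ -y_0,\ 1,\ 0)
\end{equation}
is a zero of $F$ with $(x,y,n)=(x_0,y_0,1)$.

We first fix a residue class. Choose integers $x_0,y_0$ with
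\[
(x_0,y_0)\equiv
\begin{cases}
(1,1)\pmod\ell,&\ell\mid b,\\
(0,1)\pmod\ell,&\ell\mid6a,\ \ell\nmid b,\\
(ab^2+\ell,-ab)\pmod{\ell^2},&\ell\mid d_0.
\end{cases}
\]
Then $y_0$ and $(ax_0^2+by_0^3)/d_0$ are integers coprime to $q$. Let $\vv_0$ be the corresponding vector \eqref{eq:point}, and set
\[
\Omega=\{\vv\in\Z^7:\ F(\vv)=0,\ \vv\equiv\vv_0\pmod q\}.
\]
On $\Omega$ the numbers $m,n,x,y$ are integers, and $\gcd(mnz_2,q)=1$.

Next we fix a real region. Take \eqref{eq:point} with small positive real numbers in place of $x_0,y_0$. Move $w_2$ slightly away from $0$, and adjust $C$ to keep $F=0$. On a small closed ball $\mathcal B$ centred at this point,
\begin{equation}\label{eq:ball}
A>0,\qquad z_2w_2\ne0,\qquad 0<x<1,\qquad 0<y<1,\qquad 0<m<n.
\end{equation}
Fix a smooth function $\phi\ge0$ that is supported in the interior of $\mathcal B$ and is positive at its centre.

Finally we skew the region. Put
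\[
Y=X^{1/6},\qquad T=\LL^{52},\qquad D=Y\operatorname{diag}(T^{-2},1,T^2,T,T^{-1},T,T^{-1}).
\]
Thus $D$ multiplies a coordinate of weight $j$ by $YT^{j-2}$, and $\det D=Y^7$. It multiplies $F$ and $y$ by $Y^2$, and it multiplies $m,n,x$ by $Y^3$. On $\Omega_0=\Omega\cap D\mathcal B$ we have $m,n\asymp Y^3$, $y\asymp Y^2$, and
\begin{equation}\label{eq:sizes}
A\asymp Y/T^2,\quad |z_2|,|w_2|\asymp Y/T,\quad B\ll Y,\quad z_1,w_1\ll YT,\quad C\ll YT^2.
\end{equation}
Fix $N\asymp Y^3$ with $m,n\le N$ on $\Omega_0$. For a function $f$ on $\Omega$ define
\[
\langle f\rangle=Y^{-5}\sum_{\vv\in\Omega}\phi(D^{-1}\vv)f(\vv).
\]
The singular integral
\[
\sigma_\infty=\int_\R\int_{\R^7}\phi(\mathbf u)e(\gamma F(\mathbf u))\,\mathrm d\mathbf u\,\mathrm d\gamma
\]
converges and is positive, because $\partial F/\partial C=A>0$ on $\mathcal B$.

Theorem \ref{thm:main} is deduced in Section \ref{sec:final} from the following asymptotic formula.

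\begin{theorem}\label{thm:asymp}
We have
\[
\langle\Lambda'(m)\Lambda'(n)\rangle=\frac{\sigma_\infty}{q^4\varphi(q)^2}\prod_{\ell\nmid q}\Bigl(1-\frac1{\ell^2}\Bigr)+O(\LL^{-1/24}).
\]
\end{theorem}

It rests on two propositions. Let $\varrho$ be multiplicative with $\varrho(\ell)=0$ for $\ell\mid q$. For $\ell\nmid q$ set
\[
\sigma_\ell=\frac{1-\ell^{-6}}{1-\ell^{-5}},\qquad 1-\varrho(\ell)=\frac{(1-\ell^{-2})(1-\ell^{-1})^2}{\sigma_\ell}.
\]
Put $\sigma=\sigma_\infty q^{-6}\prod_{\ell\nmid q}\sigma_\ell$.

\begin{proposition}[Type I information]\label{prop:I}
For square-free $r\le\exp(\LL^{1/2})$,
\[
\langle\mathbf 1_{r\mid mn}\rangle=\sigma\varrho(r)+O(Y^{-1/10}).
\]
Moreover, $\#\Omega_0\ll Y^5$.
\end{proposition}

\begin{proposition}[Type II information at $1/2$]\label{prop:II}
Let $\alpha,\beta$ be bounded real sequences supported on the integers in $[1,N]$ that are coprime to $P(W)$. Suppose that at least one of $\widehat\alpha,\widehat\beta$ is $O_K(N\LL^{-K})$ everywhere, for every $K>0$. Then
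\[
\langle\alpha_m\beta_n\rangle\ll\LL^{1/8}T^{-1/24}.
\]
\end{proposition}

\section{Proof of Proposition \ref{prop:I}}
We may assume that $\gcd(r,q)=1$, since otherwise $r\nmid mn$ and $\varrho(r)=0$. Let $M=qr$, and note that $M$ and $T$ are both $Y^{o(1)}$. For a class $\mathbf c$ modulo $M$ put
\[
S(\theta)=\sum_{\vv\equiv\mathbf c\ (M)}\phi(D^{-1}\vv)e(\theta F(\vv)).
\]
Let $\mathfrak M(R)$ be the set of $\theta\in\R/\Z$ with $\|s\theta\|\le R/Y^2$ for some $1\le s\le R$. It has measure $O(R^2/Y^2)$, and $\mathfrak M(Y)=\R/\Z$.

\subsection{Minor arcs}
Each partial derivative of $F$ is a non-zero multiple of one coordinate, and each coordinate occurs once. Weyl differencing therefore gives
\[
|S(\theta)|^2\ll Y^{o(1)}\Bigl(\sum_{|h|\le Y^{1+o(1)}}\min\{Y,\|h\theta\|^{-1}\}\Bigr)^7.
\]
Suppose that $R\le Y$ and $\theta\notin\mathfrak M(R)$. By Dirichlet's theorem there is a reduced fraction $u/s$ with $R<s\le Y^2/R$ and $|\theta-u/s|\le s^{-2}$. The sum over $h$ is then $\ll Y^{o(1)}(Y^2/s+Y+s)$, so $S(\theta)\ll Y^{7+o(1)}R^{-7/2}$. Summing over dyadic $R$, the complement of $\mathfrak M(Y^{1/10})$ contributes $O(Y^{5-3/20+o(1)})$ to $\int_0^1S$.

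\subsection{Major arcs}
Let $\theta=u/s+\gamma/Y^2$ with $\gcd(u,s)=1$, $s\le Y^{1/10}$ and $|\gamma|\le Y^{1/10}/s$. Poisson summation modulo $sM$ gives
\[
S(\theta)=\frac{Y^7}{M^7}\,G_{\mathbf c}(u/s)\int_{\R^7}\phi(\mathbf u)e(\gamma F(\mathbf u))\,\mathrm d\mathbf u+O(Y^{-100}).
\]
Here $G_{\mathbf c}(u/s)$ is the mean of $e(uF(\vv)/s)$ over $\vv\equiv\mathbf c\pmod M$, and differencing shows that it is $O(M^7s^{-7/2})$. The integral decays rapidly in $\gamma$. Completing the integral over $\gamma$ and the sum over $s$, we get
\[
Y^{-5}\int_0^1S(\theta)\,\mathrm d\theta=\sigma_\infty\prod_\ell\sigma_\ell(\mathbf c)+O(Y^{-3/20+o(1)}),
\]
where
\[
\sigma_\ell(\mathbf c)=\lim_{j\to\infty}\ell^{-6j}\,\#\{\vv\bmod\ell^j:\ \ell^j\mid F(\vv),\ \vv\equiv\mathbf c\bmod\gcd(M,\ell^j)\}.
\]

\subsection{Local densities}
Let $\mathbf c\equiv\vv_0\pmod q$. Since $\partial F/\partial C=1$ at $\vv_0$, the primes dividing $q$ contribute $q^{-6}$.

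Let $\ell\nmid q$. Then $F$ is non-degenerate modulo $\ell$. It has $\ell^6-1$ non-zero zeros, each of density $\ell^{-6}$. By homogeneity the zero class carries a proportion $\ell^{-5}$ of the total density. So the total density is $\sigma_\ell$.

We now count the zeros modulo $\ell$ with $mn\ne0$. There are $\ell^2-1$ choices of $w$, and by $\SL_2$-invariance we may take $w=(1,0)$. There are $\ell-1$ choices of $A=n$ and $\ell$ choices of $B$. The vector $z$ corresponds bijectively to $(x,y)$, and then $C$ is determined. The condition $ax^2+by^3\ne0$ leaves $\ell^2-\ell$ pairs. So these zeros have density
\[
(1-\ell^{-2})(1-\ell^{-1})^2=\sigma_\ell(1-\varrho(\ell)).
\]
Summing over the $Y^{o(1)}$ classes $\mathbf c$ with $r\mid mn$ proves the first claim. The second follows on taking $r=1$ and replacing $\phi$ by a smooth majorant of $\mathbf 1_{\mathcal B}$ compactly supported in $A>0$. \qed

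\section{Proof of Proposition \ref{prop:II}}
We may assume that $|\alpha|,|\beta|\le1$. Until Section \ref{sec:swap} we suppose that the Fourier hypothesis holds for $\beta$.

\subsection{Contribution from imprimitive $w$}\label{sec:imprim}
Let $j=\gcd(w_1,w_2)$. Since $j^2\mid n$, if $\beta_n\neq0$ then $j=1$ or $j\ge W$. We count the points of $\Omega_0$ with a given $j$ using \eqref{eq:sizes}. Note that $j\ll Y/T$.

There are $O(Y^2/j^2)$ choices of $w$. As $j\mid AC-B^2$, there are $O(YT^2\gcd(A,j)/j)$ choices of $C$ for given $A,B$. This gives $O(Y^3\tau(j)/j)$ choices of $Q$. The equation $F=0$ then confines $z$ to a progression with step $w/j$, which leaves $O(j)$ choices. So the terms with $j\ge W$ contribute
\[
\ll\sum_{j\ge W}\frac{\tau(j)}{j^2}\ll W^{-1/2}
\]
to $\langle\alpha_m\beta_n\rangle$, which is negligible. It remains to bound $\langle\alpha_mf\rangle$, where
\[
f(\vv)=\beta_{n(\vv)}\mathbf 1_{\gcd(w_1,w_2)=1}.
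\]

\subsection{Three applications of Cauchy--Schwarz}
Put
\[
H=\lfloor\LL T^{2/3}\rfloor,\qquad \mathcal E=\frac1H+\frac HT\ll\LL T^{-1/3}.
\]
Let $g$ be a product of boundedly many maps $U_s,V_t$, where $s,t$ are multiples of $q$ of size at most $qH$. Then $g$ permutes $\Omega$. Since $\mathsf u$ and $\mathsf v$ raise the weight by one, we have $D^{-1}U_sD=U_{s/T}$ and $D^{-1}V_tD=V_{t/T}$. Hence $D^{-1}gD=I+O(H/T)$.

It follows that $\phi(D^{-1}g^{-1}\vv)-\phi(D^{-1}\vv)$ is $O(H/T)$ and, for large $X$, vanishes outside $D\mathcal B$. As $\#\Omega_0\ll Y^5$, every bounded function $f_0$ on $\Omega$ satisfies
\begin{equation}\label{eq:shift}
\langle f_0\circ g\rangle=\langle f_0\rangle+O(\mathcal E).
\end{equation}

Suppose that $g_r$ is a one-parameter group whose elements are products of this kind when $q\mid r$ and $|r|\le qH$. Suppose also that $|f_1|\le1$ and $f_1\circ g_q=f_1$. Averaging \eqref{eq:shift} for $f_0=ff_1$ and applying Cauchy--Schwarz gives
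\begin{equation}\label{eq:cs1}
\langle ff_1\rangle^2\ll\Bigl\langle\Bigl(\frac1H\sum_{1\le j\le H}f\circ g_{qj}\Bigr)^2\Bigr\rangle+\mathcal E.
\end{equation}
Expand the square and use \eqref{eq:shift} again. The diagonal contributes $O(1/H)$, so there is a multiple $r$ of $q$ with $0<|r|\le qH$ and
\begin{equation}\label{eq:cs2}
\langle ff_1\rangle^2\ll|\langle f\cdot(f\circ g_r)\rangle|+\mathcal E.
\end{equation}

We apply this three times, using Lemma \ref{le:group}. First, $\alpha_m$ is invariant under $V_q$. By \eqref{eq:cs2}, for some $t\ne0$,
\[
\langle\alpha_mf\rangle^2\ll|\langle f\cdot(f\circ V_t)\rangle|+\mathcal E.
\]
Second, $f$ is invariant under $U_q$, so $f\circ V_t$ is invariant under $U_{q,t}$. By \eqref{eq:cs2}, for some $s\ne0$,
\[
\langle f\cdot(f\circ V_t)\rangle^2\ll|\langle f\cdot(f\circ U_{s,t})\rangle|+\mathcal E.
\]
Third, let $g_r=U_{s,t}^{-1}U_rU_{s,t}$. Then $f\circ U_{s,t}$ is invariant under $g_q$. By \eqref{eq:comm} we have $f\circ g_r=f\circ Z_{12\kappa rst}$ for $q\mid r$, and these maps $Z$ fix $w$. We apply \eqref{eq:cs1} and combine the three inequalities. With $h=12\kappa^2qst\ne0$, the result is
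\begin{equation}\label{eq:eighth}
\langle\alpha_mf\rangle^8\ll\bigl\langle\mathbf 1_{\gcd(w_1,w_2)=1}\Psi(n,w_2)\bigr\rangle+\mathcal E,
\qquad
\Psi(n,u)=\Bigl(\frac1H\sum_{1\le j\le H}\beta_{n+jhu^3}\Bigr)^2.
\end{equation}

\subsection{Bounding the average of $\Psi$}
We claim that the number of $\vv\in\Omega_0$ with $\gcd(w_1,w_2)=1$ and with given values of $n$ and $w_2=u$ is
\begin{equation}\label{eq:mult}
\ll YT\tau(|u|).
\end{equation}
We use \eqref{eq:sizes} and the equation $n=Aw_1^2+2Bw_1u+Cu^2$. Put $j=\gcd(n,u)$. Then $\gcd(A,u)=j$, so there are $O(Y/(T^2j))$ choices of $A>0$. Given $A$, the unit $w_1^2$ is determined modulo $u/j$. So $w_1$ lies in at most $2\tau(|u|)$ classes modulo $u/j$, and there are $O(T^2j\tau(|u|))$ choices of $w_1$.

Next, $2B$ is determined modulo $u$. This leaves $O(T)$ choices of $B$, each of which determines $C$. Finally, $F=0$ determines $z_2$ modulo $u$, leaving $O(1)$ choices, and it then determines $z_1$. This proves \eqref{eq:mult}.

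Let $R\asymp Y/T$ be an integer bounding $|w_2|$ on $\Omega_0$. By \eqref{eq:mult}, the first term on the right of \eqref{eq:eighth} is
\[
\ll\frac1{NR}\sum_{n\le N}\sum_{0<|u|\le R}\tau(|u|)\Psi(n,u)
\ll\LL^{3/2}\Bigl(\frac1{NR}\sum_{n\in\Z}\sum_{0<|u|\le R}\Psi(n,u)\Bigr)^{1/2}.
\]
Here we used Cauchy--Schwarz and $0\le\Psi\le1$. Now apply Lemma \ref{le:cubes} with $\eta\ll\LL^{-K}$ and $K$ large. Since $N/R^3\ll T^3$, the last expression is $\ll\LL^{3/2}H^{-1/2}\ll\LL T^{-1/3}$. Hence $\langle\alpha_mf\rangle^8\ll\LL T^{-1/3}$, as required.

\subsection{The other variable}\label{sec:swap}
Suppose instead that the Fourier hypothesis holds for $\alpha$. The map $(Q,z,w)\mapsto(Q,w,-z)$ preserves $F$, commutes with $D$, preserves \eqref{eq:sizes}, and exchanges $Q(z,z)$ with $Q(w,w)$. We apply it to $\Omega$ and $\phi$ and repeat the argument.

The role of $\beta$ is now played by the sequence $j\mapsto\mathbf 1_{ad_0\mid j}\,\alpha_{j/(ad_0)}$ on $[1,ad_0N]$, which satisfies the same Fourier bound as $\alpha$. The support condition was used only in Section \ref{sec:imprim}. In the original variables, $\gcd(z_1,z_2)$ is coprime to $q$ and divides $ad_0m$. So it is $1$ or at least $W$ whenever $\alpha_m\ne0$, which is what that step needs. \qed

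\section{Proofs of Theorems \ref{thm:asymp} and \ref{thm:main}}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:asymp}}
On $[1,N]$ both $\Lambda'$ and $\Lambda^\sharp$ are $O(\LL)$ and are supported on integers coprime to $P(W)$. Write
\[
\Lambda'(m)\Lambda'(n)-\Lambda^\sharp(m)\Lambda^\sharp(n)
=\Lambda'(m)(\Lambda'-\Lambda^\sharp)(n)+(\Lambda'-\Lambda^\sharp)(m)\Lambda^\sharp(n).
\]
By Lemma \ref{le:vino} and Proposition \ref{prop:II}, the average of each term on the right is
\[
\ll\LL^{2+1/8}T^{-1/24}=\LL^{-1/24}.
\]
By Lemma \ref{le:fl} and Proposition \ref{prop:I},
\[
\langle\Lambda^\sharp(m)\Lambda^\sharp(n)\rangle=\sigma\prod_{\ell<W}\frac{1-\varrho(\ell)}{(1-\ell^{-1})^2}+O(\LL^{-1}).
\]
Insert the definitions of $\sigma$ and $\varrho$, and complete the product with an error $O(1/W)$. This gives the stated main term. \qed

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:asymp}, there are $\gg Y^5\LL^{-2}$ points of $\Omega_0$ at which $m$ and $n$ are both prime. By \eqref{eq:main} and \eqref{eq:ball}, each of them gives integers $0<x<X^{1/2}$ and $0<y<X^{1/3}$ such that $ax^2+by^3=d_0mn$ is a product of exactly $k$ distinct primes.

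Suppose that two such points $\vv,\vv'$ give the same pair $(x,y)$. They have the same $n$, since $n$ is the largest prime factor of $ax^2+by^3$. Also $y<n$ for large $X$. By Lemma \ref{le:orbit}, $\vv'=\gamma\vv$ for some $\gamma\in\SL_2(\Z)$. By \eqref{eq:sizes} and $y\asymp Y^2$,
\[
\gamma=\begin{pmatrix}z_1'&w_1'\\z_2'&w_2'\end{pmatrix}\begin{pmatrix}z_1&w_1\\z_2&w_2\end{pmatrix}^{-1}
=\begin{pmatrix}O(1)&O(T^2)\\O(T^{-2})&O(1)\end{pmatrix}.
\]
So each pair arises $O(T^2)$ times. The number of distinct pairs is therefore
\[
\gg Y^5\LL^{-2}T^{-2}=X^{5/6}\LL^{-106},
\]
which proves the theorem. \qed

\section{Proof of Theorem \ref{thm:false}}
If $p\mid c_2$, then the Legendre symbol of $c_1y_1^3-c_2y_2^3$ modulo $p$ does not depend on $y_2$. We exploit this with a genus character, averaging over $c_1,c_2$ in order to evaluate the sum in \eqref{eq:conj}.

Fix $\eps<1/16$, and fix $\delta>0$ so small that
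\begin{equation}\label{eq:delta}
(8+2\delta)\eps<\tfrac12-2\delta.
\end{equation}
Let $\Delta=8\prod_{2<\ell\le\ell_0}\ell$, with $\ell_0$ so large that
\begin{equation}\label{eq:tail}
\sum_{\substack{t>1\\ \gcd(t,\Delta)=1}}\frac{\tau(t)^4}{t^{1+\delta}}\le\frac12.
\end{equation}
Let $p\equiv1\pmod4$ be a large prime. Implied constants in this section may depend on $a,\eps,\delta$, but not on $p$.

The numbers $p$, $\Delta$ and $d=p\Delta$ are positive fundamental discriminants. Write $\chi_p,\chi_\Delta,\chi_d$ for their Kronecker symbols. The extension $\Q(\sqrt p,\sqrt\Delta)/\Q(\sqrt d)$ is unramified at all places, so it defines a non-trivial class group character. By Kronecker's factorization of its $L$-function, its Hecke eigenvalues are $\lambda=\chi_p*\chi_\Delta$.

\subsection{Mean values in progressions}
For $p\nmid n$ we have $\lambda(n)=\chi_p(n)\sum_{c\mid n}\chi_d(c)$. The sum of $\chi_d$ over the integers of an interval that lie in one class modulo $p$ is $O(1)$. Splitting at $c=\sqrt x$ therefore gives, for $p\nmid v$,
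\[
\sum_{\substack{n\le x\\ n\equiv v\ (p)}}\lambda(n)=\chi_p(v)L(1,\chi_d)\frac xp+O(\sqrt x).
\]
We combine this with the Hecke relation
\[
\lambda(g^3n)=\sum_{t\mid\gcd(g,n)}\mu(t)\chi_d(t)\lambda(g^3/t)\lambda(n/t).
\]
For $1\le g<p$ it follows that
\begin{equation}\label{eq:prog}
\sum_{\substack{n\le x\\ n\equiv v\ (p)}}\lambda(g^3n)=\chi_p(v)\gamma_0(g)L(1,\chi_d)\frac xp+O(p^{o(1)}\sqrt x),
\end{equation}
where
\[
\gamma_0(g)=\sum_{t\mid g}\frac{\mu(t)\chi_\Delta(t)}t\lambda(g^3/t).
\]
The function $\gamma_0$ is multiplicative, is bounded by $\tau^3$, and agrees with $\chi_p$ on powers of primes dividing $\Delta$. Hence $\gamma_0=\gamma*\chi_p$, where $\gamma(1)=1$, $|\gamma|\le\tau^4$, and $\gamma$ is supported on integers coprime to $\Delta$.

\subsection{Averaging over the cubic form}
Put $\Sigma(x)=\sum_{u\le x}\chi_p(u)$. Partial summation in the Gauss sum shows that $\max_{x<p}|\Sigma(x)|\gg\sqrt p$. Choose the integer $1\le B_1<p$ to maximize $|\Sigma(B_1)|B_1^{-\delta}$. Then
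\begin{equation}\label{eq:B1}
|\Sigma(B_1)|\gg p^{1/2-\delta},\qquad |\Sigma(B_1/t)|\le t^{-\delta}|\Sigma(B_1)|\quad(t\ge1).
\end{equation}
In particular $B_1>1$. Let $J=p^{3+\delta}$, fix a smooth $\psi\ge0$ supported on $[1,2]$ with integral $1$, and put
\[
\mathcal S=\frac1{J^2}\sum_{i,j}\psi\Bigl(\frac iJ\Bigr)\psi\Bigl(\frac jJ\Bigr)
\sum_{y_1\le B_1}\sum_{y_2\le p}\lambda\bigl(|(1+pi)y_1^3-pjy_2^3|\bigr).
\]
If \eqref{eq:conj} holds, then taking $c_1=a(1+pi)$ and $c_2=apj$ gives
\begin{equation}\label{eq:upper}
\mathcal S\ll p^{1+(8+2\delta)\eps}.
\end{equation}

We now evaluate $\mathcal S$. Fix $(y_1,y_2)=g(u_1,u_2)$ with $\gcd(u_1,u_2)=1$, and put $R=J\max\{u_1,u_2\}^3$. The argument of $\lambda$ is $g^3|u_1^3+ph|$, where $h=iu_1^3-ju_2^3$. The pairs $(i,j)$ with a given $h$ form a progression with step $(u_2^3,u_1^3)$, whose entries are at most $Jp^{-\delta}$.

By Poisson summation, the total weight of these pairs is $\omega(h)+O(p^{-100})$. Here $\omega$ is the probability density of $J(\xi_1u_1^3-\xi_2u_2^3)$, for independent $\xi_1,\xi_2$ with density $\psi$. Only $|h|\le2R$ occurs, and $\int|\omega'|\ll1/R$. We use partial summation and \eqref{eq:prog}, recalling that $\chi_p$ is even. This shows that $(y_1,y_2)$ contributes
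\[
L(1,\chi_d)\gamma_0(g)\chi_p(u_1)+O(p^{1/2+o(1)}R^{-1/2})
=L(1,\chi_d)\sum_{t\mid g}\gamma(t)\chi_p(y_1/t)+O(1/p).
\]
Summing over $y_1$ and $y_2$, we get
\[
\mathcal S=L(1,\chi_d)\sum_{t\ge1}\gamma(t)\lfloor p/t\rfloor\Sigma(B_1/t)+O(p).
\]
By \eqref{eq:tail} and \eqref{eq:B1}, the sum over $t$ has absolute value at least $\frac12p|\Sigma(B_1)|$. Siegel's theorem gives $L(1,\chi_d)\gg p^{-\delta}$. Hence $|\mathcal S|\gg p^{3/2-2\delta}$. In view of \eqref{eq:delta}, this contradicts \eqref{eq:upper} for large $p$. \qed

\begin{thebibliography}{99}

\bibitem{Ber} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. 148 (1998), 945--1040.

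\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.

\bibitem{GMPP} L. Grimmelt, J. Merikoski, M. Pandey and A. Pascadi, \emph{Primes and the M\"obius function over quadratic polynomials}, arXiv:2610.41356.

\bibitem{HB} D. R. Heath-Brown, \emph{Primes represented by $x^3+2y^3$}, Acta Math. 186 (2001), 1--84.

\bibitem{HJ} S. Howe and K. Joshi, \emph{Asymptotics of conductors of elliptic curves over $\Q$}, arXiv:1201.4566.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{M} J. Merikoski, \emph{On primes represented by $aX^2+bY^3$}, arXiv:2503.05396.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

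\bibitem{TZ} T. Tao and T. Ziegler, \emph{Narrow progressions in the primes}, in: Analytic Number Theory, Springer, 2015, 357--379.

\bibitem{Ter} J. Ter\"av\"ainen, \emph{On the Liouville function at polynomial arguments}, Amer. J. Math. 146 (2024), 1115--1167.

\bibitem{V} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.

\end{thebibliography}
\end{document}
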